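\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\geod}{{\rm geod}}
\newcommand{\dwp}{d_{\rm WP}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cp}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Renormalized volume, Weil-Petersson distance\\ and the genus of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

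\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a convex cocompact structure on a relatively acylindrical 3-manifold $(N;S)$, at Weil-Petersson distance $d$ from the structure $M_\geod$ whose convex core boundary facing $S$ is totally geodesic. We prove that $V_R(M)-V_R(M_\geod)\ge c\min\{d,d^2/g\}$, where $g$ is the largest genus of a component of $S$ and $c$ is universal. Up to the value of $c$, this is optimal for every $g$ and every $d$. For quasifuchsian manifolds the optimal bound is $c\min\{d,d^2\}$, with no dependence on the genus. The proof uses steepest descent in the $L^1$ metric on Teichm\"uller space. It also shows that the volume of a pseudo-Anosov mapping torus lies between $1/2$ and $3/2$ times the $L^1$ translation length of the monodromy.
\end{abstract}

\section{Introduction}

By a theorem of Brock \cite{Br1}, the convex core volume $V_C$ of a quasifuchsian manifold $Q(X,Y)$ is coarsely equal to the Weil-Petersson distance $\dwp(X,Y)$, with constants that depend on the surface $S$. The \emph{renormalized volume} $V_R$ is a smooth substitute for $V_C$ whose differential is a Schwarzian derivative \cite{TT,KS}. Schlenker \cite{Sch} used it to make one half of Brock's theorem explicit:
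$$V_R(Q(X,Y))\le 3\sqrt{\tfrac\pi2|\chi(S)|}\,\dwp(X,Y).$$
Our subject is the other half.

Let $N$ be a compact orientable hyperbolizable 3-manifold without torus boundary, and let $S$ be a union of incompressible boundary components. The pair $(N;S)$ is \emph{relatively acylindrical} if no essential annulus has both boundary curves in $S$. Fixing a conformal structure $X$ on $\partial N-S$ gives a space $CC(N;S,X)\cong\Teich(S)$ of convex cocompact structures. Exactly one of them, $M_\geod$, has totally geodesic convex core boundary facing $S$. The basic examples are acylindrical manifolds, with $S=\partial N$, and Bers slices, where $M_\geod=Q(X,X)$.

Write $d(M)$ for the Weil-Petersson distance in $\Teich(S)$ from $M$ to $M_\geod$. Bridgeman, Brock and Bromberg \cite[Theorem A]{BBB2} proved that
\begin{equation}\label{old}
V_R(M)-V_R(M_\geod)\ge A(S)\,(d(M)-\delta),
\end{equation}
with $\delta$ universal and $A(S)>0$ decaying at least exponentially in the genus. We determine the best lower bound up to a universal factor. Throughout, $g$ is the largest genus of a component of $S$.

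\begin{bigthm}\label{A}
There is a universal constant $c>0$ such that, for every relatively acylindrical $(N;S)$ and every $M\in CC(N;S,X)$,
$$V_R(M)-V_R(M_\geod)\ge c\min\{d(M),\,d(M)^2/g\}.$$
\end{bigthm}

Thus \eqref{old} holds with $A(S)=c/g$ and $\delta=1$, and it also holds with $A(S)=c$ and $\delta=g/4$. When $S=\partial N$ the same bound holds for $V_C$, because $V_C\ge V_R$ with equality at $M_\geod$. In a Bers slice the genus disappears.

\begin{bigthm}\label{B}
There is a universal constant $c>0$ such that, for every closed surface $S$ of genus at least two and all $X,Y\in\Teich(S)$, with $d=\dwp(X,Y)$,
$$c\min\{d,d^2\}\le V_R(Q(X,Y))\le\tfrac34d^2 .$$
In particular $V_C(Q(X,Y))\ge c\,(d-\frac14)$.
\end{bigthm}

Neither lower bound can be improved, except in the value of $c$.

\begin{bigthm}\label{C}
There is a universal constant $C$ such that for every $g\ge2$ and $d>0$ there are
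\begin{enumerate}
\item an acylindrical $N$ whose boundary components all have genus $g$, and $M\in CC(N)$ with $d(M)=d$ and $V_R(M)-V_R(M_\geod)\le C\min\{d,d^2/g\}$;
\item surfaces $X,Y$ of genus $g$ with $\dwp(X,Y)=d$ and $V_R(Q(X,Y))\le C\min\{d,d^2\}$.
\end{enumerate}
\end{bigthm}

In particular, \eqref{old} is false if $A(S)$ and $\delta$ are both required to be universal.

The best upper and lower linear bounds in terms of $\dwp$ cannot be expected to match, since a $k$-fold cover multiplies volume by $k$ and $\dwp$ by $\sqrt k$. They do match in the $L^1$ metric $d_1$, the Finsler metric dual to the hyperbolic sup norm on quadratic differentials.

\begin{bigthm}\label{D}
For $0<\eta<1/2$ and $X,Y\in\Teich(S)$,
$$\eta\left(d_1(X,Y)-2\pi|\chi(S)|\tanh^{-1}(2\eta)\right)\le V_R(Q(X,Y))\le\tfrac32\,d_1(X,Y).$$
\end{bigthm}

\begin{bigcor}\label{E}
Let $\psi$ be a pseudo-Anosov map of a closed surface, with mapping torus $M_\psi$, Weil-Petersson translation length $\|\psi\|_{\rm WP}$, and stable $L^1$ translation length $\|\psi\|_1=\lim d_1(X,\psi^nX)/n$. Then, with $c$ universal,
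$$\tfrac12\|\psi\|_1\le\vol(M_\psi)\le\tfrac32\|\psi\|_1\qquad\text{and}\qquad\vol(M_\psi)\ge c\,\|\psi\|_{\rm WP}.$$
\end{bigcor}

\subsection{Steepest descent in the $L^1$ metric}

The proof of \eqref{old} follows the Weil-Petersson gradient flow of $V_R$, whose speed is the $L^2$ norm of the Schwarzian $\phi$. That speed vanishes at certain noded surfaces, and much of the loss in $A(S)$ comes from getting past them. In the $L^1$ metric the slope of $V_R$ is $\|\phi\|_\infty$, and nodes are no obstacle: opening one lowers $V_R$ at the largest possible rate, $3/2$. Our proof has three parts.
\begin{itemize}
\item One can always descend, at a definite $L^1$ slope, to a point where $\|\phi\|_\infty$ is small (Theorem \ref{descent}).
\item At such points the skinning map contracts the Weil-Petersson metric by a factor $1-c/g$ (Theorem \ref{contract}).
\item In every genus, $\dwp\le C(d_1+\sqrt{d_1})$ (Proposition \ref{compare}).
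\end{itemize}
Section \ref{lower} combines these with the gradient flow, run for a total time of order $g$.

\subsection{Constants and earlier work}

According to \cite{BBB2}, the method there gives $A(S)$ of size $e^{-O(g^2)}$ at best. In the quasifuchsian case the combinatorial method of Aougab, Taylor and Webb \cite{ATW} gives a multiplicative constant of size $e^{-O(g\log g)}$. For mapping tori, Brock \cite{Br2} proved the last inequality of Corollary \ref{E} with a constant depending on the genus. Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW} proved an analogue of \eqref{old} in universal Teichm\"uller space, where there are no thin parts. A recent preprint of Rudd \cite{Ru} also concerns volume and Weil-Petersson translation length. We have not been able to consult it, and do not know whether it overlaps with Corollary \ref{E}.

We borrow several ideas. The use of the gradient flow, the Ahlfors-Weill theorem and iteration of the skinning map is from \cite{BBB2}. Bridgeman, Bromberg and Vargas Pallete \cite{BBV} proved that the gradient flow converges, and the description of $\phi$ in a collar by complex length in Section \ref{desc} is modeled on theirs. Contraction of the skinning map through cancellation in ``spots'' is due to McMullen \cite{McM} for the Teichm\"uller metric; Cremaschi and Dello Schiavo \cite{CD} give an effective version. The $L^p$ metrics appear in \cite{Maz,Wu,Li}. The upper bound in Theorem \ref{D} is just Nehari's inequality. Masai \cite{Mas} defined a different distance, from $V_R$ itself, whose translation length is $\vol(M_\psi)$, and Masai and Matsuda \cite{MM} point out that the sup norm governs it.

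\subsection{Questions}

We have not computed $c$, and we do not know the best constants to replace $1/2$ and $3/2$ in Corollary \ref{E}. If $S$ carries essential annuli then $M_\geod$ should be replaced by a set of noded structures. We do not treat that case.

\section{Background and notation}

The letters $c,C$ denote positive constants that may change from line to line. They, and the constants implied by $O(\cdot)$, are universal unless a dependence is indicated.

\subsubsection*{Metrics on Teichm\"uller space}

Let $\rho_Y$ be the area density of the hyperbolic metric on $Y$, and $dA_Y$ its area form. For a holomorphic quadratic differential $q$, let $\|q\|_p$ be the $L^p(dA_Y)$ norm of $|q|/\rho_Y$. A Beltrami differential $\mu$ pairs with $q$ by $\langle q,\mu\rangle=\int q\mu\,dx\,dy$. For a tangent vector $v$ and $1/p+1/p'=1$, put
$$\|v\|_p=\sup_q|\langle q,v\rangle|/\|q\|_{p'}=\inf_{[\mu]=v}\|\mu\|_p .$$
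Let $d_p$ be the associated distance. Then $d_2=\dwp$, and $d_\infty=d_T$ is the Teichm\"uller distance. Also $d_1\le2\pi|\chi(S)|\,d_T$.

Balls $B(x,r)$ are taken in the universal cover. For a function $F\ge0$ and a measure $\mathfrak m$ on $Y$, unfolding gives
\begin{equation}\label{fubini}
\int_YF(x)\,\mathfrak m(B(x,1))\,dA_Y(x)=\int_Y\Big(\int_{B(x,1)}F\,dA_Y\Big)d\mathfrak m(x).
\end{equation}
A \emph{harmonic} Beltrami differential $\mu=\bar q/\rho_Y$ satisfies the mean value inequality $|\mu(x)|^2\le C\int_{B(x,1)}|\mu|^2dA_Y$. For any $\mu$, let $\mu^\#(x)$ be the essential supremum of $|\mu|$ on $B(x,1)$. If $\mu$ is harmonic then $\|\mu^\#\|_2\le C\|\mu\|_2$.

\begin{lemma}\label{qc}
If $\|\mu\|_\infty\le1/2$, the path $Y^{t\mu}$, $0\le t\le1$, obtained by deforming $Y$ by $t\mu$ has Weil-Petersson length at most $C\|\mu^\#\|_2$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the pullback of hyperbolic area under the 3-quasiconformal map $Y\to Y^{t\mu}$. The squared speed is at most $C\int|\mu|^2d\mathfrak m$. Quasiconformal distortion gives $\mathfrak m(B(x,1))\le C$. Apply \eqref{fubini} with $F=1$ to the measure $|\mu|^2\mathfrak m$.
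\end{proof}

\subsubsection*{Renormalized volume}

Fix a relatively acylindrical $(N;S)$ and $X$. For $Y\in\Teich(S)$ let $M_Y=\mathbb H^3/\Gamma$ be the corresponding manifold, and put $V(Y)=V_R(M_Y)$. Let $\Omega_Y$ be the part of the domain of discontinuity that covers $Y$. Its components $U$ are quasidiscs, and the stabilizers of distinct components intersect trivially. The Schwarzians of their Riemann maps descend to a quadratic differential $\phi_Y$ on $Y$. We use the following facts, with $V_R$ normalized as in \cite{BBB2}.
\begin{itemize}
\item[(V1)] $dV(v)=\Re\langle\phi_Y,v\rangle$ \cite{TT,KS}. Nehari's bound $\|\phi_Y\|_\infty\le3/2$ therefore makes $V$ a $\frac32$-Lipschitz function for $d_1$.
\item[(V2)] $\phi_Y$ vanishes only at the point $Y_\geod$ corresponding to $M_\geod$, and $V\ge V(Y_\geod)$ \cite{BBB2}.
\item[(V3)] $V_C-\frac12L\le V_R\le V_C-\frac14L$, where $L$ is the length of the bending lamination \cite{BBB1}. Moreover $L$ is bounded in terms of $\chi(\partial N)$ and a lower bound for the lengths of compressible curves on the conformal boundary \cite{BC}. So $L$ is bounded on $CC(N;S,X)$.
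\end{itemize}
The 1-neighborhood of the convex core has volume at most $V_C+C(|\chi(\partial N)|+L)$. By (V3), this volume is bounded on each sublevel set of $V$.

\subsubsection*{The Bers embedding and the skinning map}

Let $\beta_Y(Y')$ be the Schwarzian on the $Y$ side of $Q(Y,Y')$, taken componentwise if $S$ is disconnected. For a component $U$ of $\Omega_Y$, let $U^*$ be the exterior of $U$. The \emph{skinning map} $\sigma$ sends $Y$ to the mirror image of $Z=(\bigsqcup U^*)/\Gamma$. Thus $\phi_Y=\beta_Y(\sigma Y)$, and $Y_\geod$ is the only fixed point of $\sigma$. The map $\sigma$ is 1-Lipschitz for $d_T$. For a Bers slice it is constant.

\begin{lemma}\label{bers}
Let $\beta=\beta_Y(Y')$.
\begin{enumerate}
\item $\|\beta\|_p\le\frac32d_p(Y,Y')$ for $p=2,\infty$.
\item If $\|\beta\|_\infty<1/2$, there is a path from $Y$ to $Y'$ of Teichm\"uller length at most $\tanh^{-1}(2\|\beta\|_\infty)$. If $\|\beta\|_\infty\le1/4$, its Weil-Petersson length is at most $C\|\beta\|_2$.
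\end{enumerate}
\end{lemma}

\begin{proof}
Let $U,U^*$ cover $Y$ and the mirror of $Y'$. Deforming by $\mu$ on $U^*$ changes $\beta$ at the rate $-\frac6\pi\int_{U^*}\mu(w)(w-z)^{-4}$. The area theorem gives $\int_{U^*}|w-z|^{-4}\le\frac\pi4\rho_U(z)$, and likewise with $U$ and $U^*$ exchanged. By Schur's test the derivative of $\beta_Y$ has $L^p$ norm at most $3/2$, which proves (1). By the Ahlfors-Weill theorem \cite{Le}, $Y'=Y^\mu$ with $\mu=-2\bar\beta/\rho_Y$. So (2) follows from Lemma \ref{qc}.
\end{proof}

\subsubsection*{Collars}

Let $\gamma$ be a short closed geodesic on $Y$, of length $\ell_\gamma$, and put $m_\gamma=\pi/\ell_\gamma$. Its annular cover is $\{\zeta=x+iy:0<y<m_\gamma\}/\Z$, with line element $\ell_\gamma|d\zeta|/\sin(\ell_\gamma y)$. By the collar lemma, the cylinders $\{\frac12<y<m_\gamma-\frac12\}$ of distinct short geodesics embed disjointly. Let $A_\gamma=\{2\le y\le m_\gamma-2\}$.

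Given a family $\tau$ of short geodesics and complex numbers $s_\gamma=a_\gamma+ib_\gamma$ with $a_\gamma>4$, let $Y(s)$ be obtained by deforming each $A_\gamma$ by the affine map
$$x+iy\mapsto x+2i+i(y-2)\frac{s_\gamma-4}{m_\gamma-4}.$$
This family is holomorphic in $s$, and $Y(m)=Y$. We write $A_\gamma=\{2\le y\le a_\gamma-2\}$ for the deformed cylinder too. The tangent vector $\dot s$ is represented by $-\dot s_\gamma/(2(a_\gamma-4))$ on $A_\gamma$. Hence, if $r_\gamma(q)=\int_0^1q(x+iy)\,dx$ is the constant Fourier coefficient of $q$ on $A_\gamma$,
\begin{equation}\label{pair}
\langle q,\dot s\rangle=-\tfrac12\sum_\gamma r_\gamma(q)\,\dot s_\gamma .
\end{equation}

\begin{lemma}\label{collar}
There is a universal $m_0$ with the following property. Suppose all $m_\gamma,a_\gamma\ge m_0$, and let $e$ be the largest of the numbers $m_\gamma^{-2},a_\gamma^{-2}$. Up to a factor $1+O(e)\in[\frac12,2]$, the hyperbolic metric of $Y(s)$ agrees with that of $Y$ off the cylinders $A_\gamma$, and with $(\pi/a_\gamma)|d\zeta|/\sin(\pi y/a_\gamma)$ on $A_\gamma$. Moreover $\ell_\gamma(Y(s))=(1+O(e))\pi/a_\gamma$, and
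$$\|\dot s\|_1\le(1+O(e))\frac{\pi^2}2\sum_\gamma\frac{|\dot s_\gamma|}{a_\gamma^2},\qquad\|\dot s\|_2^2\le C\sum_\gamma\frac{|\dot s_\gamma|^2}{a_\gamma^3}.$$
\end{lemma}

\begin{proof}
We graft the two metrics, as in \cite{W1}. On $1\le y\le2$ both conformal factors equal $(1+O(e))/y$ in $C^2$, and similarly at the other end. Interpolating there gives a conformal metric of curvature $-1+O(e)$. By the maximum principle it is within a factor $1+O(e)$ of the hyperbolic metric. The middle circle of $A_\gamma$ is a geodesic of the grafted metric, which gives the length estimate.

Integrating over the middle circle gives $|r_\gamma(q)|\le(1+O(e))(\pi/a_\gamma)^2\|q\|_\infty$. Integrating over the middle third of $A_\gamma$ gives $a_\gamma^3|r_\gamma(q)|^2\le C\int_{A_\gamma}|q|^2/\rho$. Now use \eqref{pair}.
\end{proof}

\section{Contraction of the skinning map}

\begin{theorem}\label{contract}
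There are universal constants $\eta_0,c_0>0$ such that if $\|\phi_Y\|_\infty\le\eta_0$, then $d\sigma_Y$ has Weil-Petersson operator norm at most $1-c_0/g$.
\end{theorem}

In this section $\|\phi_Y\|_\infty\le\eta$ with $\eta$ small. We write $o(1)$ for a quantity that tends to zero with $\eta$, uniformly in everything else. Euclidean area is denoted $|\cdot|$.

\subsection{The spots}

Points of $Z$ are orbits of pairs $(U,w)$ with $w\in U^*$. Let $\Sigma\subset Z$ be the open set where $w\in\Omega_Y$, and let $p\colon\Sigma\to Y$ send $(U,w)$ to the image of $w$. The fiber over this point is indexed by the components $U$ not containing $w$. Since stabilizers intersect trivially, each component of $\Sigma$, called a \emph{spot}, is a disc on which $p$ is a universal covering map. If $\tilde\mu$ denotes $p^*\mu$ extended by zero, then $d\sigma[\mu]$ is the mirror image of $[\tilde\mu]$.

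For $x=(U,w)\in\Sigma$ with $w$ in the component $U_0$, put
$$\theta(x)=\rho_{U^*}(w)/\rho_{U_0}(w),$$
and put $\theta=0$ off $\Sigma$. Then
\begin{equation}\label{push}
\int_\Sigma F\,dA_Z=\int_Y\sum_{p(x)=w}\theta(x)F(x)\,dA_Y(w).
\end{equation}
In uniformizing coordinates centered at $w$, the inclusion $U_0\subset U^*$ is a univalent map $h\colon\D\to\D$ with $h(0)=0$ and $|h'(0)|^2=\theta(x)$.

\begin{lemma}\label{incl}
Let $\theta(x)=1-t$. Then $t\ge1/g$. The set $\D-h(\D)$ has area at most $\pi t$ and lies in $\{|z|\ge1-2\sqrt t\}$. As $t\to0$, the map $h$ approaches a rotation, uniformly on compact sets.
\end{lemma}

\begin{proof}
The spot embeds in a component of $Z$, so
$$4\pi(g-1)\ge\int_\D\frac{4|h'|^2}{(1-|h|^2)^2}=\sum_{j\ge1}\frac4j\int_\D|(h^j)'|^2\ge4\pi\sum_{j\ge1}\theta(x)^j .$$
This gives $t\ge1/g$. (It is a version of Basmajian's collar bound \cite{Bas}.) Next, $|h(\D)|\ge\pi|h'(0)|^2$. If $h$ omits a point of modulus $r$, Koebe's quarter theorem applied to the composition of $h$ with a rotated Koebe function gives $4r/(1+r)^2\ge|h'(0)|$. Hence $1-r\le2\sqrt t$. The last claim follows from the Schwarz lemma and normal families.
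\end{proof}

In particular there is a universal $a_0\in(0,\frac12)$ such that the 1-neighborhood in $Z$ of $\{\theta\le\frac12\}$ lies in $\{\theta\le1-a_0\}$.

By the Ahlfors-Weill theorem, the Riemann map of each $U$ has a $(1+o(1))$-quasiconformal extension to the sphere. By reflection, so does the Riemann map of $U^*$, whose Schwarzian therefore has norm $o(1)$. Suppose $\infty\in U^*$, and let $F\colon\{|z|>1\}\to U^*$ be a Riemann map fixing $\infty$, so that $|F'(\infty)|$ is the capacity $\cp(U)$. Then
\begin{equation}\label{round}
|U|=(1-o(1))\,\pi\cp(U)^2,\qquad|F(G)|\le C|G|^{3/4}\cp(U)^2\quad\text{for }G\subset\{1<|z|\le2\}.
\end{equation}
The first statement follows from compactness of normalized quasiconformal maps. The second is Astala's theorem \cite{Ast} that $K$-quasiconformal maps distort area with exponent $1/K$, with $K\le4/3$.

For $w\in Y$ define the \emph{thickness} $t(w)=1-\max_{p(x)=w}\theta(x)$, with $t=1$ if the fiber is empty. So $t\ge1/g$. We also write $t$ for $t\circ p$. For $\delta\le1/16$ put
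$$E_\delta=\{w\in Y:t(w)<\delta\},\qquad H_\delta=\{x\in p^{-1}(E_\delta):\theta(x)\le\tfrac12\}.$$
For a harmonic Beltrami differential $\nu$ on $Z$, put $I(a)=\int_{\{\theta\le1-a\}}|\nu|^2dA_Z$.

\begin{lemma}\label{sums}
If $\eta$ is small enough, the following hold.
\begin{enumerate}
\item $\sum_{p(x)=w}\theta(x)\le1+o(1)$. Hence over each $w\in E_\delta$ exactly one point is not in $H_\delta$, and it has $\theta=1-t(w)$.
\item For $w\in E_\delta$, the sum of $\theta$ over $p^{-1}(w)\cap H_\delta$ is at most $Ct(w)^{3/4}$.
\item $\int_{H_\delta}t^{-1/4}|\nu|^2dA_Z\le C\delta^{1/8}I(a_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $w=\infty\in U_0$ and the complement of $U_0$ has capacity one. Then $\theta(U,w)=\cp(U)^2$. The components $U\ne U_0$ are disjoint and lie in the complement of $U_0$, which has area at most $\pi$. So (1) follows from \eqref{round}.

For (2), let $U_1$ realize the maximum of $\theta$, and let $F$ be the Riemann map of $U_1^*$. The other components lie in $U_1^*-U_0=F(G)$. By Lemma \ref{incl}, $G\subset\{1<|z|\le2\}$ and $|G|\le Ct(w)$. Apply both parts of \eqref{round}.

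For (3), we first show that every unit ball $B\subset U^*$ meets the lift of $H_\delta$ in hyperbolic area at most $C\delta^{3/8}$. Take a Riemann map $\D\to U^*$ sending $0$ to the center of $B$. Normalize the sphere so that its quasiconformal extension fixes $0$ and $\infty$ and has derivative one at $0$. Then $\infty\in U$, $|U^*|\le C$, and $\rho_{U^*}\le C$ on $B$.

If $(U,w)\in H_\delta$, then $\theta(U_1,w)>1-\delta$ for some $U_1\ne U$. The component containing $w$ does not contain $\infty$. By Lemma \ref{incl}, the distance from $w$ to $\infty$ in $U_1^*$ is therefore at least that from $0$ to $1-2\sqrt\delta$ in $\D$. So $w$ lies in the image of $\{1<|z|\le(1-2\sqrt\delta)^{-1}\}$ under the Riemann map of $U_1^*$. By \eqref{round} this image has area at most $C\delta^{3/8}|U_1|$. Summing over the disjoint sets $U_1\subset U^*$ proves the claim.

Summing over dyadic ranges of $t$, the measure $t^{-1/4}1_{H_\delta}dA_Z$ gives each unit ball mass at most $C\delta^{1/8}$. It gives no mass to balls centered outside $\{\theta\le1-a_0\}$. Now (3) follows from the mean value inequality and \eqref{fubini}.
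\end{proof}

\subsection{Cancellation in a spot}

A Beltrami differential cannot be harmonic for two really different metrics. The next lemma makes this quantitative.

\begin{lemma}\label{cancel}
For each $a>0$ there are $\eta(a),C(a)>0$ with the following property. Let $\eta\le\eta(a)$, and let $\mu$ and $\nu$ be harmonic on $Y$ and $Z$. If $x\in\Sigma$ and $\theta(x)\le1-a$, then
$$|\nu(x)|^2\le C(a)\int_B|\tilde\mu-\nu|^2\,p^*dA_Y,$$
where $B$ is the unit ball about $x$ in the metric pulled back from $Y$.
\end{lemma}

\begin{proof}
Identify the spot with $\D$, so that $x=0$ and $\theta=|h'|^2(1-|z|^2)^2/(1-|h|^2)^2$. Put $\hat\theta=\theta/\theta(0)$. By Koebe's distortion theorem, $\log\hat\theta$ and its derivatives are uniformly bounded on $B$. Fix two disjoint closed round annuli in $B$ centered at $0$. We claim that for small $\eta$ we have $|\partial\log\theta|\ge c(a)$ on one of them.

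If not, take a sequence of counterexamples with $\eta\to0$. The Schwarzian of $h$ tends to zero by the chain rule. After passing to a subsequence, $h/h'(0)\to z/(1-bz)$ and $h'(0)\to\lambda$ with $|\lambda|<1$. Then $\hat\theta^{-1/2}$ converges smoothly to
$$\frac{|1-bz|^2-|\lambda|^2|z|^2}{1-|z|^2}.$$
In the hyperboloid model this is a nonconstant affine function, so it has at most one critical point. One of the annuli misses that point, a contradiction.

Write $\tilde\mu=\bar q/\rho$ and $\nu=\bar\psi/(\hat\theta\rho)$, where $q,\psi$ are holomorphic and $\rho=\rho_\D$. Then
$$\partial\big(\rho(\nu-\tilde\mu)\big)=-\bar\psi\,\hat\theta^{-1}\partial\log\theta .$$
Let $\omega$ be a fixed smooth radial function of integral one supported in the good annulus, and let $\chi=\omega\hat\theta/\partial\log\theta$. Integration by parts gives
$$4\nu(0)=\bar\psi(0)=\int\omega\bar\psi=\int\rho(\nu-\tilde\mu)\,\partial\chi .$$
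Since $|\partial\chi|\le C(a)$, the lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{contract}}

Let $\mu$ be harmonic on $Y$, and let $\nu$ be the harmonic representative of $[\tilde\mu]$. It is the orthogonal projection of $\tilde\mu$, so
$$\|\nu\|_2^2=\int_Z\big(|\tilde\mu|^2-|\tilde\mu-\nu|^2\big)\,dA_Z .$$
Let $\delta$ be small, to be fixed below. Write $E=E_\delta$, $H=H_\delta$, $R=p^{-1}(Y-E)$, and
$$\cD=\int_{Z-H}|\tilde\mu-\nu|^2dA_Z .$$

On $H$ the integrand in the formula for $\|\nu\|_2^2$ is at most $2|\tilde\mu||\nu|\le\epsilon t^{1/4}|\tilde\mu|^2+\epsilon^{-1}t^{-1/4}|\nu|^2$. By \eqref{push} and Lemma \ref{sums}(2), for a small universal $\epsilon$ the first term contributes at most $\frac12\int_Et|\mu|^2dA_Y$. The integral of $|\tilde\mu|^2$ over $p^{-1}(E)-H$ is $\int_E(1-t)|\mu|^2dA_Y$. With Lemma \ref{sums}(3) this gives
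\begin{equation}\label{acct}
\|\nu\|_2^2\le\int_E(1-\tfrac t2)|\mu|^2dA_Y+\int_R|\tilde\mu|^2dA_Z-\cD+C\delta^{1/8}I(a_0).
\end{equation}

By the last part of Lemma \ref{incl}, the 1-neighborhood of $H$ in the metric pulled back from $Y$ lies in $H_{\delta'}$, where $\delta'\to0$ as $\delta\to0$. Apply Lemma \ref{cancel} at each point of $\Sigma\cap\{\theta\le1-a\}$ outside $H_{\delta'}$; the ball $B$ about such a point misses $H$. Multiply by $\theta(x)$, which is comparable to $\theta$ on $B$, and integrate over $x$ against $p^*dA_Y$. Off $\Sigma$ we have $|\nu|=|\tilde\mu-\nu|$, and on $H_{\delta'}$ we use Lemma \ref{sums}(3). The result is
\begin{equation}\label{Ia}
I(a)\le C(a)\,\cD+C(\delta')^{1/8}I(a_0)\qquad\text{for }\eta\le\eta(a).
\end{equation}

First take $a=a_0$. For small $\delta$ this gives $I(a_0)\le C\cD$, with $C$ independent of $\delta$. Fix a universal $\delta$ so small that the last term of \eqref{acct} is at most $\cD/2$. Now take $a=\delta$ in \eqref{Ia}, to get $I(\delta)\le C\cD$. Since $R$ misses $H$ and lies in $\{\theta\le1-\delta\}$,
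$$\int_R|\tilde\mu|^2dA_Z\le2\cD+2I(\delta)\le C_1\cD$$
with $C_1\ge1$ universal. Substituting in \eqref{acct}, and using \eqref{push} and Lemma \ref{sums}(1), we obtain
$$\|\nu\|_2^2\le\int_E(1-\tfrac t2)|\mu|^2dA_Y+\Big(1-\frac1{2C_1}\Big)(1+o(1))\int_{Y-E}|\mu|^2dA_Y .$$
As $t\ge1/g$, the theorem follows once $\eta$ is below a universal constant. \qed

\section{Descent in the $L^1$ metric}\label{desc}

\begin{theorem}\label{descent}
Let $0<\eta<\eta'<3/2$. For every $Y\in\Teich(S)$ there is $Y'\in\Teich(S)$ with
$$\|\phi_{Y'}\|_\infty\le\eta'\qquad\text{and}\qquad V(Y')+\eta\,d_1(Y,Y')\le V(Y).$$
\end{theorem}

If $d_1$ were complete this would follow from Ekeland's variational principle. So the task is to keep away from nodes. The constants used for that may depend on $N$ and $X$, since they do not appear in the conclusion.

Let $\gamma$ be a short geodesic on $Y$, and regard it as an element of $\Gamma$ stabilizing a component $U$ of $\Omega_Y$. Put its repelling and attracting fixed points at $0$ and $\infty$. With a branch of the logarithm on $U$, its complex length is $\cL=\log\gamma z-\log z$. Put $\cM=2\pi/\cL$. In the coordinate $\xi=\cL^{-1}\log z$, the quotient $\C^*/\langle\gamma\rangle$ is the torus
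$$T=\C/(\Z+i\cM\Z).$$
It is foliated by horizontal circles of length one, of total height $\Re\cM$. It contains the annulus $U/\langle\gamma\rangle$, of modulus $m_\gamma$. This gives Bers' inequality $m_\gamma\le\Re\cM$. When the volume is bounded, that inequality is nearly an equality.

\begin{lemma}\label{torus}
Given $V_0$, there is $h=h(N,S,X,V_0)$ such that $\Re\cM\le m_\gamma+h$ whenever $V(Y)\le V_0$ and $m_\gamma$ exceeds a universal constant.
\end{lemma}

\begin{proof}
By extremal length, the horizontal circles contained in $U/\langle\gamma\rangle$ have total height at most $m_\gamma$. Each other circle contains a point $\xi$ outside this annulus. We claim that $\xi$ is within a distance $R_0=R_0(X)\ge2$ of the image of the limit set.

If not, $z=e^{\cL\xi}$ maps the disc of radius $R_0$ about $\xi$ into a single component $U'\ne U$ of the domain of discontinuity. This disc contains $\xi+1$, so $\gamma U'=U'$. By acylindricity $U'$ covers a component of $X$. By the Schwarz lemma, $[\xi,\xi+1]$ projects to an essential loop on $X$ of length $O(1/R_0)$. This is impossible for large $R_0$.

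It follows that there are limit points $\xi_1,\dots,\xi_n\in T$ whose heights are pairwise at least one apart, with
$$n\ge\frac{\Re\cM-m_\gamma}{2R_0+2}.$$
Let $z_j=e^{\cL\xi_j}$, and let $p_j=(z_j,\Lambda|\cL||z_j|)$ in the upper half-space. Each $p_j$ lies on the geodesic from $z_j$ to $\infty$, hence in the convex hull of the limit set. Since $|\cL|\le2\pi/m_\gamma$ is small, we can fix a universal $\Lambda$ so that $\gamma$ moves each $p_j$ less than half the Margulis constant.

Two points of the $\gamma$-invariant cone $\{(z,\Lambda|\cL||z|)\}$, lying over $z$ and $ze^u$ with $|\Im u|\le\pi$, are at a distance $r$ with
$$\cosh r\ge1+2|\sinh(u/2)|^2/(\Lambda|\cL|)^2 .$$
For two distinct points of the form $\gamma^kp_j$ we have $|u|\ge|\cL|$, so they are a definite distance apart.

By the Margulis lemma, an element of $\Gamma$ taking some $p_i$ very close to some $p_j$ commutes with $\gamma$. By acylindricity it preserves $U$. As $\gamma$ is primitive in the stabilizer of $U$, that element is a power of $\gamma$. So the $p_j$ are centers of disjoint embedded balls of a definite radius in the 1-neighborhood of the convex core of $M_Y$. The volume of this neighborhood is bounded, and so is $n$.
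\end{proof}

\begin{lemma}\label{escape}
Given $V_0$ and $\eta<3/2$, there are $\ell_*,\epsilon_*>0$, depending also on $(N;S,X)$, with the following property. If $V(Y)\le V_0$ and $Y$ has a closed geodesic $\gamma$ shorter than $\ell_*$, then some $Y'$ satisfies
$$V(Y')+\eta\,d_1(Y,Y')\le V(Y)-\epsilon_* .$$
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$ and then a large $a_*$. Suppose $m=m_\gamma\ge2a_*$. Consider the family $Y(s)$ for the single curve $\gamma$, with $s=a+ib$ and $a\ge a_*$. Join $m$ to $s$ by moving far to the right, then vertically, then back. Lemma \ref{collar} gives
\begin{equation}\label{far}
d_1(Y,Y(s))\le C(1/m+1/a).
\end{equation}
So $V(Y(s))\le V_0+1$.

The function $\cM(s)$ is holomorphic. Since $A_\gamma$ has modulus $a-4$, we have $\Re\cM\ge a-4$. With Lemmas \ref{collar} and \ref{torus}, for $a_*$ large,
$$0\le\Re(\cM(s)-s+4)\le\epsilon a\qquad(a\ge a_*).$$
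The Schwarz lemma for the half-plane then gives $|\cM'(s)-1|\le2\epsilon$ for $a\ge2a_*$. Hence $\Im\cM(2a_*+ib_*)=0$ for some $b_*$. Along the ray $s=a+ib_*$, $a\ge2a_*$, we get $\cM=(1+O(\epsilon))a$. Writing $\ell=\ell_\gamma(Y(s))$, we have on this ray
$$\cL=(1+O(\epsilon))\frac{2\pi}a,\qquad\ell=(1+O(\epsilon))\frac\pi a .$$

Next we compute $r_\gamma(\phi)$. On the strip covering $A_\gamma$, the Kleinian and Fuchsian developing maps are $e^{\cL u(\zeta)}$ and $e^{\ell v(\zeta)}$, where $u$ and $v$ are univalent and commute with $\zeta\mapsto\zeta+1$. The function $u'-1$ is periodic with mean zero. By Koebe's theorem it is bounded on the lines at distance one from the sides of the strip. So it and its derivatives are $O(e^{-\pi a})$ on the middle line. The same holds for $v$. The differential $\phi$ is the difference of the Schwarzians of the two developing maps, so
$$r_\gamma(\phi)=\tfrac12(\ell^2-\cL^2)+O(e^{-\pi a})=-(1+O(\epsilon))\frac{3\pi^2}{2a^2}.$$

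By (V1) and \eqref{pair}, $dV/da=(1+O(\epsilon))3\pi^2/(4a^2)$ along the ray. By Lemma \ref{collar}, the $L^1$ speed is at most $(1+O(\epsilon))\pi^2/(2a^2)$. Put $Y'=Y(2a_*+ib_*)$ and $Y''=Y(m+ib_*)$. Then
$$V(Y'')-V(Y')-\eta\,d_1(Y'',Y')\ge\Big(\frac32-\eta-O(\epsilon)\Big)\frac{\pi^2}2\Big(\frac1{2a_*}-\frac1m\Big).$$
By \eqref{far} and (V1), replacing $Y''$ by $Y$ changes the left side by $O(1/m)$. Choose $\epsilon$ so that the first factor is positive, then $a_*$ as above, and finally $\ell_*$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
The function $F=V+\eta\,d_1(Y,\cdot)$ is continuous and bounded below, and $d_T$ is complete. By Ekeland's principle \cite{Ek} there are points $Y_n$ with
$$F(Y_n)\le\min\{F(Y),\ \inf F+1/n\},\qquad F\ge F(Y_n)-\tfrac1n\,d_T(Y_n,\cdot).$$
Apply Lemma \ref{escape} with $V_0=V(Y)$. Once $1/n<\epsilon_*$, the surface $Y_n$ has no closed geodesic shorter than $\ell_*$, since otherwise $F$ would take a value below $\inf F$.

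On such a surface $\|q\|_\infty\le C(\ell_*)\|q\|_1$, so $\|v\|_\infty\le C(\ell_*)\|v\|_1$. The second inequality above therefore gives $|dV(v)|\le(\eta+C(\ell_*)/n)\|v\|_1$ at $Y_n$. By (V1) this says $\|\phi_{Y_n}\|_\infty\le\eta+C(\ell_*)/n$. Take $Y'=Y_n$ with $n$ large.
\end{proof}

\section{The lower bounds}\label{lower}

Put $k=g$ in general, and $k=1$ for a Bers slice.

\begin{prop}\label{loj}
There is a universal $r_0>0$ such that if $d_T(Y,\sigma Y)\le r_0$, then $\dwp(Y,Y_\geod)\le Ck\|\phi_Y\|_2$.
\end{prop}

\begin{proof}
By Lemma \ref{bers}, $\|\phi_Y\|_\infty\le\frac32r_0$. For small $r_0$ there is then a path $\alpha$ from $Y$ to $\sigma Y$ of Teichm\"uller length at most $4r_0$ and Weil-Petersson length at most $C\|\phi_Y\|_2$. For a Bers slice $\sigma Y=Y_\geod$, and we are done.

In general, since $\sigma$ is 1-Lipschitz for $d_T$, it moves every point of every path $\sigma^j\alpha$ a Teichm\"uller distance at most $9r_0$. So $\|\phi\|_\infty\le14r_0\le\eta_0$ on all these paths. By Theorem \ref{contract}, their Weil-Petersson lengths have sum at most $Cg\|\phi_Y\|_2$. The points $\sigma^jY$ are thus Cauchy for $\dwp$, and they stay in a compact Teichm\"uller ball about $Y_\geod$. So they converge to a fixed point, which must be $Y_\geod$.
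\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\Delta=V(Y)-V(Y_\geod)$. Fix a universal $\eta>0$ with $\tanh^{-1}(4\eta)\le e^{-3}r_0$. Starting at $Y$, perform the following pair of moves $k$ times.
\begin{enumerate}
\item Jump to a point with $\|\phi\|_\infty\le2\eta$, using Theorem \ref{descent} with $\eta'=2\eta$.
\item Follow the Weil-Petersson gradient flow $\dot Y=-[\bar\phi/\rho]$ for unit time.
\end{enumerate}
The flow exists for all time because its Teichm\"uller speed is at most $\|\phi\|_\infty\le3/2$.

Along the flow put $f(t)=d_T(Y_t,\sigma Y_t)$. By Lemma \ref{bers}, $f\le e^{-3}r_0$ at the start of each flow segment, and $f'\le2\|\phi\|_\infty\le3f$ almost everywhere. So Proposition \ref{loj} applies at every point of every flow segment.

Let $\Delta_1,\dots,\Delta_{2k}\ge0$ be the amounts by which the moves lower $V$. By (V2) their sum is at most $\Delta$. A jump covers $L^1$ distance at most $\Delta_i/\eta$, hence Weil-Petersson distance at most $C(\Delta_i+\sqrt{\Delta_i})$ by Proposition \ref{compare}. A flow segment has $\Delta_i=\int\|\phi\|_2^2\,dt$, so its Weil-Petersson length is at most $\sqrt{\Delta_i}$. Every point visited is therefore within Weil-Petersson distance $C(\Delta+\sqrt{k\Delta})$ of $Y$.

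The total flow time is $k$, so $\|\phi\|_2^2\le\Delta/k$ at some point of a flow segment. By Proposition \ref{loj} that point is within $C\sqrt{k\Delta}$ of $Y_\geod$. Hence
$$d:=\dwp(Y,Y_\geod)\le C(\Delta+\sqrt{k\Delta}),$$
which gives $\Delta\ge c\min\{d,d^2/k\}$.

For the upper bound in Theorem \ref{B}, let $Y_t$ be the unit speed Weil-Petersson geodesic from $X$ to $Y$. By Lemma \ref{bers}, $\|\phi_{Y_t}\|_2=\|\beta_{Y_t}(X)\|_2\le\frac32t$. Now integrate (V1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D} and Corollary \ref{E}]
The upper bound in Theorem \ref{D} is (V1). For the lower bound, take $Y'$ from Theorem \ref{descent} with $\eta<\eta'<1/2$. Then $V(Y)\ge\eta\,d_1(Y,Y')$, and Lemma \ref{bers} gives $d_1(Y',X)\le2\pi|\chi(S)|\tanh^{-1}(2\eta')$. Use the triangle inequality and let $\eta'\to\eta$.

By \cite{BB,KM} and (V3), $V_R(Q(X,\psi^{2n}X))/2n\to\vol(M_\psi)$. Also $\dwp(X,\psi^nX)/n\to\|\psi\|_{\rm WP}>0$ by \cite{DW}. Divide the inequalities of Theorems \ref{B} and \ref{D} by $2n$, let $n\to\infty$, and then let $\eta\to1/2$.
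\end{proof}

\section{Examples}

This section proves Theorem \ref{C}.

\subsubsection*{The manifolds}

Let $n=2g+2$. The L\"obell polyhedron $L_n$ is the compact right-angled polyhedron with two regular $n$-gonal faces separated by two rings of $n$ pentagons. By a formula of Mednykh and Vesnin (see \cite{BD}), the distance $\epsilon$ between the $n$-gons satisfies $\cosh\epsilon=\cos(\pi/n)/\cos(2\pi/n)$. So $\epsilon=O(1/g)$.

Color the pentagons of one ring alternately $1,2$ and those of the other ring $3,4$. This defines a homomorphism onto $(\Z/2)^4$ from the group generated by reflections in the pentagons. Its kernel is torsion free and preserves orientation. The resulting manifold $N_1$ consists of 16 copies of $L_n$. It has eight totally geodesic boundary components, each tiled by four $n$-gons and so of genus $g$.

Mark one copy of $L_n$ in $N_1$, and choose two boundary components disjoint from it. Reflecting alternately in these produces a chain $N_k$ of $k$ copies of $N_1$. It has totally geodesic boundary, so it is acylindrical and is the convex core of its $M_\geod$. The $n$-gons of the $k$ marked polyhedra lie on $2k$ different boundary components.

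\subsubsection*{The linear range}

Two adjacent sides of an $n$-gon extend to closed geodesics $\alpha,\alpha'$ on a boundary component of $N_1$. They have universally bounded length and meet once. Let $\psi=T_\alpha T_{\alpha'}^{-1}$, a product of Dehn twists, and let $Y=Y_\geod$. A Fenchel-Nielsen twist along a curve of bounded length has bounded $L^1$ speed, so $d_1(Y,\psi Y)\le C$.

The map $\psi$ is pseudo-Anosov on the one-holed torus filled by $\alpha$ and $\alpha'$. Pinching the boundary of this torus gives a stratum of the CAT(0) Weil-Petersson completion. Its closure is convex and has the completed Teichm\"uller space of the punctured torus as a factor \cite{W2,DW}. Projection to that factor is 1-Lipschitz and equivariant, so $\dwp(Y,\psi^jY)\ge cj$.

Thus for $d\ge1$ a path of $L^1$ length at most $Cd$ leads from $Y$ to a point at Weil-Petersson distance $d$. By (V1), $V$ rises by at most $Cd$ along it. This proves (1) for $d\ge g$. The same argument in the Bers slice based at this boundary component proves (2) for $d\ge1$. For $d\le1$, part (2) follows from Theorem \ref{B}.

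\subsubsection*{The quadratic range}

It remains to find $M$ with $d(M)=d$ and $V_R(M)-V_R(M_\geod)\le Cd^2/g$. For any finite set of genera this is clear: use the linear example for $d\ge1$, and for $d\le1$ use that $Y_\geod$ is a critical point of the smooth function $V$ for $N_1$. So assume that $g$ is large.

We need a standard estimate. Let $\Phi(z)=z+b/z+\cdots$ be quasiconformal, with compactly supported Beltrami coefficient $\lambda$ and $\|\lambda\|_\infty\le4/5$. Then $\pi b=\int\bar\partial\Phi$ and $\bar\partial\Phi=\lambda+\lambda(\partial\Phi-1)$. Since $\partial\Phi-1$ and $\bar\partial\Phi$ have equal $L^2$ norms,
\begin{equation}\label{pert}
\Big|\pi b-\int\lambda\Big|\le5\int|\lambda|^2 .
\end{equation}
The Schwarzian of $\Phi$ at $\infty$ is $-6b$. After rotating the sphere, this shows that the Schwarzian of such a map, at any point a definite distance from the support of $\lambda$, is $O(\int|\lambda|)$ in spherical norms.

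Lift a marked polyhedron of $N_k$ so that its $n$-gons face the components $U_0=\D$ and $U_1=\{|z|>e^\epsilon\}$ and are centered at $0$ and $\infty$. The inradius $r$ of the $n$-gon has $\cosh r=1/(\sqrt2\sin(\pi/n))$. So the polygon in $U_0$ contains $\{|z|\le1-C/g\}$.

Fix a nonzero smooth radial function $0\le\mu_0\le1/2$ supported in $\{|z|\le1/4\}$. For $0\le s\le1$, put the Beltrami coefficient $s\mu_0$ on $U_0$, and put its reflection in $|z|=e^{\epsilon/2}$ on $U_1$. Do this for all $k$ marked polyhedra and extend equivariantly. This gives a coefficient $\mu_s$ on the sphere and a path $Y_s$ starting at $Y_\geod$.

In the normalization above, every other translate of a support lies within $O(1/g)$ of the unit circle. Let $\mu_0^*$ be the reflection of $\mu_0$ in the unit circle. Then $\mu_s-s(\mu_0+\mu_0^*)$ vanishes on $\{|z|<1/2\}$ and has spherical $L^1$ norm $O(s/g)$.

Let $F$, $G$, $W$ be the quasiconformal maps fixing $0,1,\infty$ whose coefficients are, respectively, $\mu_s$, the symmetric extension of $\mu_s|_\D$, and $s(\mu_0+\mu_0^*)$. The maps $W$ form a fixed compact family of diffeomorphisms. So $F\circ W^{-1}$ and $G\circ W^{-1}$ are conformal on $W(\{|z|<1/2\})$ and have coefficients of $L^1$ norm $O(s/g)$. Their Schwarzians are therefore $O(s/g)$ on $W(\{|z|\le1/4\})$.

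The Riemann map of $F(U_0)$ is $F\circ G^{-1}$. By the chain rule, $|\phi_{Y_s}|/\rho=O(s/g)$ on $G(\{|z|\le1/4\})$. The same argument applies to $U_1$. The tangent vector to $Y_s$ is bounded and is supported on these $2k$ sets of bounded area. So (V1) gives
$$V(Y_s)-V(Y_\geod)\le Cks^2/g .$$

To bound the distance from below, let $\beta=\beta_{Y_\geod}(Y_s)$. Up to reflection, on the component covered by $U_0$ it is the Schwarzian outside $\D$ of the map with coefficient $\lambda=\mu_s1_\D$. By \eqref{pert},
$$\pi b=s\int\mu_0+O(s/g)+O(s^2).$$
So $|b|\ge cs$ for $g$ large and $s\le s_0$, with $s_0$ universal. The mean value inequality, applied on an embedded disc in each of $k$ components, gives $\|\beta\|_2^2\ge cks^2$. By Lemma \ref{bers},
$$\dwp(Y_\geod,Y_s)\ge c\sqrt k\,s .$$
Given $d$, choose $k$ with $c\sqrt k\,s_0\ge d$. Some $s\le s_0$ then has $\dwp(Y_\geod,Y_s)=d$. For this $s$ we have $ks^2\le Cd^2$, so $V(Y_s)-V(Y_\geod)\le Cd^2/g$. \qed

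\appendix
\section{Appendix: Comparing the $L^1$ and Weil-Petersson metrics}

\begin{prop}\label{compare}
There is a universal $C$ such that $\dwp\le C(d_1+\sqrt{d_1})$ on $\Teich(S)$, for every closed $S$.
\end{prop}

The Weil-Petersson \emph{length} of a path obeys no such bound, because the path may deform many collars one after another. We rearrange it so that they are deformed simultaneously.

\begin{proof}
By subdivision it suffices to prove the following. If $Y_t$, $0\le t\le1$, is a regular smooth path of $L^1$ length $\epsilon\le\epsilon_0$, with $\epsilon_0$ universal, then $\dwp(Y_0,Y_1)\le C\sqrt\epsilon$.

\medskip\noindent\emph{A family of deformations.}
Let $\tau$ be the set of closed geodesics on $Y_0$ with $m_\gamma\ge2m_0$, and let $B$ be the complement of their cylinders $A_\gamma$. The injectivity radius is bounded below on $B$. So there are disjoint embedded discs $D_i\subset B$ of a universal radius such that each point of $B$ is joined to some $D_i$ by a path of bounded length in $B$.

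Consider pairs $(\nu,s)$, where $\nu$ is a Beltrami differential supported on $\bigcup D_i$ with $\|\nu\|_\infty<1/2$, and $a_\gamma=\Re s_\gamma>m_0$ for all $\gamma\in\tau$. Let $\Pi(\nu,s)$ be the surface $Y_0(s)$ deformed by $\nu$. Let $f\colon Y_0(s)\to\Pi(\nu,s)$ be the associated 3-quasiconformal map. The map $\Pi$ is holomorphic. Give its domain the Finsler norm
$$|(\dot\nu,\dot s)|=\sum_i\|\dot\nu\|_{L^\infty(D_i)}+\sum_\gamma|\dot s_\gamma|/a_\gamma^2 .$$

\medskip\noindent\emph{Lifting vectors.}
We claim that each tangent vector $v$ at $\Pi(\nu,s)$ has a lift of norm at most $C\|v\|_1$. By duality and \eqref{pair}, it suffices to show that every holomorphic quadratic differential $q$ on $\Pi(\nu,s)$ with $\|q\|_\infty=1$ satisfies
\begin{equation}\label{dual}
\max_i\int_{f(D_i)}|q|+\max_\gamma a_\gamma^2|r_\gamma(q)|\ge c .
\end{equation}
Let $|q|/\rho$ attain its maximum at $z$.

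The lift of $f$ is conformal on a ball of definite radius about each point of $\{3\le y\le a_\gamma-3\}\subset A_\gamma$. By quasiconformal distortion and Koebe's theorem, $f$ changes the hyperbolic metric at these points by a bounded factor. Put $y'=\min\{y,a_\gamma-y\}$. By Lemma \ref{collar}, $\rho$ is comparable to $(y')^{-2}$ on this subcylinder. In particular $|q|\le C$ on its boundary. The Fourier expansion then gives $|q-r_\gamma(q)|\le Ce^{-2\pi y'}$, and so
$$|q|/\rho\le Ca_\gamma^2|r_\gamma(q)|+C(y')^2e^{-2\pi y'} .$$
This proves \eqref{dual} if $z$ lies in some $A_\gamma$ with $y'$ larger than a suitable universal constant.

Otherwise $z$ is within a bounded distance of some $f(D_i)$, which contains a disc of definite radius. Since $|q|/\rho\le1$ everywhere, with equality at $z$, a normal families argument gives $\int_{f(D_i)}|q|\ge c$. This proves the claim.

\medskip\noindent\emph{Lifting the path.}
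By the claim and the implicit function theorem, a lift of $Y_t$ can always be continued for a short time with speed at most $2C\|\dot Y_t\|_1$. Start at $(0,m)$. Along such a lift $\|\nu\|_\infty\le2C\epsilon$ and $|1/a_\gamma-1/m_\gamma|\le2C\epsilon$. So for small $\epsilon_0$ the lift stays away from the boundary of the domain. Also $a_\gamma-4\le\pi/\ell_\gamma(Y_t)$ stays bounded. A partial lift therefore converges at the end of its interval of definition, and the whole path lifts.

We obtain $Y_1=\Pi(\nu,s)$ with
$$\sum_i\|\nu\|_{L^\infty(D_i)}+\sum_\gamma\epsilon_\gamma\le C\epsilon,$$
where $\epsilon_\gamma$ is the length of a path from $m_\gamma$ to $s_\gamma$ in the metric $|ds|/(\Re s)^2$.

\medskip\noindent\emph{Rearranging.}
On $Y_0(s)$ we have $\|\nu^\#\|_2\le C\sum_i\|\nu\|_{L^\infty(D_i)}$. So $\dwp(Y_0(s),Y_1)\le C\epsilon$ by Lemma \ref{qc}.

Next we join $m_\gamma$ to $s_\gamma$ by a path of length at most $7\sqrt{\epsilon_\gamma}$ in the metric $|ds|/(\Re s)^{3/2}$. If $\epsilon_\gamma\le1/(2m_\gamma)$, then $\Re s\le2m_\gamma$ on the given path, whose length in the new metric is at most $\sqrt{2m_\gamma}\,\epsilon_\gamma\le\sqrt{\epsilon_\gamma}$. Otherwise $1/m_\gamma\le2\epsilon_\gamma$ and $1/a_\gamma\le3\epsilon_\gamma$. In that case move far to the right, then vertically, then back. The length of this path can be made arbitrarily close to $2/\sqrt{m_\gamma}+2/\sqrt{a_\gamma}<7\sqrt{\epsilon_\gamma}$.

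Traverse all these paths simultaneously, each at constant speed, in unit time. By Lemma \ref{collar},
$$\dwp(Y_0,Y_0(s))\le C\Big(\sum_\gamma\epsilon_\gamma\Big)^{1/2}\le C\sqrt\epsilon .\qedhere$$
\end{proof}

\begin{thebibliography}{BBVW}
\small
\bibitem[ATW]{ATW} T. Aougab, S. Taylor and R. Webb, Effective Masur-Minsky distance formulas and applications to hyperbolic 3-manifolds, preprint.
\bibitem[Ast]{Ast} K. Astala, Area distortion of quasiconformal mappings, Acta Math. 173 (1994).
\bibitem[Bas]{Bas} A. Basmajian, Tubular neighborhoods of totally geodesic hypersurfaces in hyperbolic manifolds, Invent. Math. 117 (1994).
\bibitem[BD]{BD} N. Bogachev and S. Douba, Geometric and arithmetic properties of L\"obell polyhedra, arXiv:2304.12590.
\bibitem[BBB1]{BBB1} M. Bridgeman, J. Brock and K. Bromberg, Schwarzian derivatives, projective structures, and the Weil-Petersson gradient flow for renormalized volume, Duke Math. J. 168 (2019).
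\bibitem[BBB2]{BBB2} M. Bridgeman, J. Brock and K. Bromberg, The Weil-Petersson gradient flow of renormalized volume and 3-dimensional convex cores, Geom. Topol. 27 (2023); arXiv:2003.00337.
\bibitem[BBV]{BBV} M. Bridgeman, K. Bromberg and F. Vargas Pallete, Convergence of the gradient flow of renormalized volume to convex cores with totally geodesic boundary, Compos. Math. 159 (2023).
\bibitem[BBVW]{BBVW} M. Bridgeman, K. Bromberg, F. Vargas Pallete and Y. Wang, Universal Liouville action as a renormalized volume and its gradient flow, Duke Math. J. 174 (2025).
\bibitem[BC]{BC} M. Bridgeman and R. Canary, Bounding the bending of a hyperbolic 3-manifold, Pacific J. Math. 218 (2005).
\bibitem[Br1]{Br1} J. Brock, The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores, J. Amer. Math. Soc. 16 (2003).
\bibitem[Br2]{Br2} J. Brock, Weil-Petersson translation distance and volumes of mapping tori, Comm. Anal. Geom. 11 (2003).
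\bibitem[BB]{BB} J. Brock and K. Bromberg, Inflexibility, Weil-Petersson distance, and volumes of fibered 3-manifolds, Math. Res. Lett. 23 (2016).
\bibitem[CD]{CD} T. Cremaschi and L. Dello Schiavo, Effective contraction of skinning maps, arXiv:2111.07472.
\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, Classification of Weil-Petersson isometries, Amer. J. Math. 125 (2003).
\bibitem[Ek]{Ek} I. Ekeland, On the variational principle, J. Math. Anal. Appl. 47 (1974).
\bibitem[KM]{KM} S. Kojima and G. McShane, Normalized entropy versus volume for pseudo-Anosovs, Geom. Topol. 22 (2018).
\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, On the renormalized volume of hyperbolic 3-manifolds, Comm. Math. Phys. 279 (2008).
\bibitem[Le]{Le} O. Lehto, Univalent functions and Teichm\"uller spaces, Springer, 1987.
\bibitem[Li]{Li} H. Li, Sharp barycentric costs in Teichm\"uller space, arXiv:2611.32448.
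\bibitem[Mas]{Mas} H. Masai, Compactification and distance on Teichm\"uller space via renormalized volume, arXiv:2108.06059.
\bibitem[MM]{MM} H. Masai and R. Matsuda, Numerical analysis on one-dimensional Teichm\"uller spaces via renormalized volume, arXiv:2612.08535.
\bibitem[Maz]{Maz} F. Mazzoli, The dual volume of quasi-Fuchsian manifolds and the Weil-Petersson distance, arXiv:1907.04754.
\bibitem[McM]{McM} C. McMullen, Iteration on Teichm\"uller space, Invent. Math. 99 (1990).
\bibitem[Ru]{Ru} C. G. Rudd, Scalar curvature, volume, and Weil-Petersson translation length, arXiv:2610.21885.
\bibitem[Sch]{Sch} J.-M. Schlenker, The renormalized volume and the volume of the convex core of quasifuchsian manifolds, Math. Res. Lett. 20 (2013).
\bibitem[TT]{TT} L. Takhtajan and L.-P. Teo, Liouville action and Weil-Petersson metric on deformation spaces, global Kleinian reciprocity and holography, Comm. Math. Phys. 239 (2003).
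\bibitem[W1]{W1} S. Wolpert, The hyperbolic metric and the geometry of the universal curve, J. Differential Geom. 31 (1990).
\bibitem[W2]{W2} S. Wolpert, Geometry of the Weil-Petersson completion of Teichm\"uller space, Surveys in Differential Geometry VIII (2003).
\bibitem[Wu]{Wu} Y. Wu, Systole functions and Weil-Petersson geometry, arXiv:2307.06035.
\end{thebibliography}

\end{document}
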